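# The extremal function for clique immersions, and a negative answer to the Dvořák–Yepremyan problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine asymptotically the maximum number of edges in an $n$-vertex graph with no immersion of $K_t$, uniformly in $n$, for both weak and strong immersions. In particular, the average degree that forces a $K_t$-immersion is $(2+o(1))t$. We show that minimum degree $t$ does not force a $K_t$-immersion, which answers a question of Dvořák and Yepremyan; in fact $(25/24-o(1))t$ is necessary. We also prove that graphs with no strong $K_t$-immersion are $(3/2+o(1))t$-colourable. The best previous constants were $3.54$ for weak immersions and $11$ for strong immersions.

## 1. Introduction

Graphs are finite and simple. An *immersion* of $F$ in $G$ maps the vertices of $F$ to distinct *branch vertices* of $G$, and the edges of $F$ to pairwise edge-disjoint paths joining the corresponding branch vertices. It is *strong* if no branch vertex is interior to one of these paths. Let $\operatorname{si}(G)$ be the largest order of a complete graph strongly immersed in $G$.

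### Previous results

Lescure and Meyniel [16] conjectured that $\operatorname{si}(G)\ge\chi(G)$. Abu-Khzam and Langston [1] made the same conjecture for ordinary (weak) immersions. The weak version is known for $\chi(G)\le7$ [9, 16], and both versions were recently proved for graphs with independence number two [6, 7].

The general bounds come through degree conditions. Let $f(t)$ be the least integer such that minimum degree at least $f(t)$ forces a $K_t$-immersion.

- DeVos, Dvořák, Fox, McDonald, Mohar and Scheide [8] proved that minimum degree $200t$ forces a strong $K_t$-immersion. Dvořák and Yepremyan [10] improved this to $11t+7$.
- Gauthier, Le and Wollan [12] proved $f(t)\le7t+7$, so $(7t+7)n$ edges force a $K_t$-immersion. They also showed that chromatic number $3.54t+4$ forces one.
- Liu, Wang and Yang [18] showed that average degree $(1+o(1))t$ suffices in graphs excluding a fixed bipartite subgraph.
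- The best lower bound was $f(t)\ge t$ for $t\ge8$, due to Seymour (for $t=10$) and to [4, 8].

Dvořák and Yepremyan [10] asked whether minimum degree $t$ always suffices. A positive answer would imply the Abu-Khzam–Langston conjecture. This question and the problem of finding the average degree threshold are discussed in [17, Section 4].

### New results

Put
$$\phi_d(n)=\sum_{i=0}^{n-1}\min\{i,d\}.$$
Thus $\phi_d(n)=\binom n2$ for $n\le d+1$, and $\phi_d(n)=dn-\binom{d+1}2$ for $n\ge d$. The join of $K_d$ with an independent set of size $n-d$ has $\phi_d(n)$ edges. It has no $K_{d+2}$-immersion, since at most $d$ of its vertices have degree greater than $d$. We show that this example is asymptotically extremal.

**Theorem 1.** For every $\varepsilon>0$ there is $d_0$ such that, for all integers $d\ge d_0$ and all $n$, every $n$-vertex graph $G$ with more than $\phi_d(n)$ edges satisfies $\operatorname{si}(G)\ge(1-\varepsilon)d$.

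Consequently, the maximum number of edges in an $n$-vertex graph with no $K_t$-immersion, weak or strong, is
$$(1+o(1))\left(tn-t^2/2\right)\qquad\text{as }t\to\infty,\text{ uniformly in }n\ge t.$$
The average degree threshold is therefore $(2+o(1))t$ for both notions.

**Theorem 2.** For every integer $m\ge1$ there is a $(75m-1)$-regular graph with no immersion of $K_{72m}$.

Together these theorems give
$$(25/24-o(1))\,t\le f(t)\le(2+o(1))\,t.$$

**Theorem 3.** As $\chi(G)\to\infty$, we have $\operatorname{si}(G)\ge(2/3-o(1))\chi(G)$. Equivalently, graphs with no strong $K_t$-immersion have chromatic number at most $(3/2+o(1))t$.

In particular, an $n$-vertex graph with independence number $\alpha$ has $\operatorname{si}(G)\ge(2/3-o(1))n/\alpha$ as $n/\alpha\to\infty$. For $\alpha\ge5$ this improves the recent bound of about $n/(2\alpha-2)$ in [3]. The colouring conjectures themselves, and the correct constant for $f(t)$, remain open.

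### Method

Our final lifting step follows the one that Colucci, Erdős, Győri and Mezei [5] used for terminal-pairability in $K_{n,n}$. They first spread the demands evenly over the host graph. They then choose all the remaining detours ("liftings") at once, by an asymptotically optimal list edge colouring.

Our demands are the non-adjacent pairs of a proposed branch set. In dense graphs we spread them by flows and choose routes simultaneously by a hypergraph matching theorem. In large expanders we spread them by random walks. In both cases a list edge colouring lifts the demands that remain.

**Notation.** For a vertex set $S$, let $e(S)$ count the edges inside $S$, let $\partial(S)$ count the edges leaving $S$, and put $\operatorname{vol}(S)=\sum_{v\in S}\deg v$. Let $e(X,Y)$ count the adjacent ordered pairs in $X\times Y$. Strong immersions compose, so $\operatorname{si}(G)\ge\operatorname{si}(F)$ whenever $F$ is strongly immersed in $G$.

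## 2. Proof of Theorem 2

Take disjoint cliques $A,B,A',B'$ with $|A|=|A'|=60m$ and $|B|=|B'|=18m$. Split each of $A$ and $B$ into six equal parts, and join the $i$th part of $A$ completely to the $j$th part of $B$ whenever $i\ne j$. Each vertex of $A$ then has $15m$ neighbours in $B$, and each vertex of $B$ has $50m$ neighbours in $A$. Join $A'$ to $B'$ in the same way. Finally, add a $7m$-regular bipartite graph between $B$ and $B'$. Every degree is $75m-1$.

Suppose that $T$ is the branch set of a $K_{72m}$-immersion. Edge-disjointness gives
$$\partial(S)\ge|T\cap S|\,|T\setminus S|\qquad\text{for every vertex set }S.\tag{1}$$

By symmetry, assume $|T\cap(A'\cup B')|\le36m$. Since $\partial(A\cup B)=126m^2<2m\cdot70m$, inequality (1) gives $|T\cap(A'\cup B')|<2m$. Hence $y=|T\setminus A|$ satisfies $12m\le y<20m$. Since $\partial(A)=900m^2<18m\cdot54m$, inequality (1) further gives $y<18m$.

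Choose $Y$ with $T\cap B\subseteq Y\subseteq B$ and $|Y|=y$, and put $S=A\cup(B\setminus Y)$. Then $|T\setminus S|=y$, whereas
$$\begin{aligned}\partial(S)&=50my+y(18m-y)+7m(18m-y)\\&=y(72m-y)+126m^2-11my\\&\le y(72m-y)-6m^2.\end{aligned}$$
This contradicts (1). ∎

## 3. Tools

The first lemma is the list-colouring lifting step of [5]. Similar arguments appear in [8, 10].

**Lemma 4.** Let $0<\beta<1/4$. If $F$ has $N$ vertices and at most $\beta^2N^2/2$ non-adjacent pairs, then $\operatorname{si}(F)\ge\lfloor(1-4\beta)N\rfloor$.

*Proof.* At most $\beta N$ vertices have more than $\beta N$ non-neighbours. Choose a set $T$ of $\lfloor(1-4\beta)N\rfloor$ other vertices, and let $D$ be the complement of $F[T]$.

Give each edge $xy$ of $D$ the list of common neighbours of $x$ and $y$ in $F$ outside $T$. Each list has size at least $2\beta N$, and each edge of $D$ meets fewer than $2\beta N$ others. So $D$ has a proper edge colouring from these lists.

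If $xy$ receives colour $z$, route it along $xzy$. These paths are edge-disjoint because the colouring is proper. Together with $F[T]$ they form a strong clique immersion on $T$. ∎

We use two published results. The first is the weak regularity lemma. The second is Kahn's fractional form of the Frankl–Rödl–Pippenger theorem.

**Theorem A** (Frieze and Kannan [11]). For every $\xi>0$ there is $K(\xi)$ such that every $n$-vertex graph has a vertex partition into at most $K(\xi)$ parts $V_i$, and numbers $\rho_{ij}\in[0,1]$, satisfying
$$\Big|e(X,Y)-\sum_{i,j}\rho_{ij}|X\cap V_i||Y\cap V_j|\Big|\le\xi n^2$$
for all vertex sets $X,Y$.

**Theorem B** (Kahn [14]). For every $\ell$ and $\eta>0$ there is $\delta>0$ with the following property. Suppose the edges of a hypergraph have size at most $\ell$ and carry nonnegative weights, with total weight $W$. Suppose each vertex lies in edges of total weight at most $1$, and each pair of distinct vertices lies in edges of total weight at most $\delta$. Then the hypergraph has a matching of size at least $(1-\eta)W$.

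## 4. Dense graphs

**Proposition 5.** Fix $0<\varepsilon<1$ and $C>0$. If $d$ is sufficiently large and $G$ has $n\le Cd$ vertices and more than $\phi_d(n)$ edges, then $\operatorname{si}(G)\ge(1-\varepsilon)d$.

*Proof.* Asymptotic notation refers to $d\to\infty$ with $\varepsilon$ and $C$ fixed. All estimates are uniform over the graphs, vertices and sets involved. Put $\beta=\varepsilon/5$ and $\eta=\beta^2/4$.

**Step 1: connectivity.** By passing to a minimal induced subgraph that satisfies the hypothesis, we may assume $e(S)\le\phi_d(|S|)$ for every proper subset $S$ of $V=V(G)$. Note that $n\ge d+2$. For $1\le s=|S|\le n/2$,
$$\partial(S)>\phi_d(n)-\phi_d(n-s)-\phi_d(s)=\sum_{i=0}^{r-1}\min\{n-s,\ d-i\},\qquad r=\min\{s,d\}.$$
Taking $s=1$ shows that every degree exceeds $d$.

Since $n-s\ge\max\{r,d/2\}$ and $r\le d$, the terms with indices $i$ and $r-1-i$ sum to at least $d$. Therefore
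$$\partial(S)\ge\frac d2\min\{|S|,\ |V\setminus S|,\ d\}\qquad\text{for all }S\subseteq V.\tag{2}$$

The number of non-adjacent pairs in $G$ is less than $\binom n2-\phi_d(n)=\binom{n-d}2$. If $n\le(1+\beta)d$, Lemma 4 finishes the proof. So assume $n>(1+\beta)d$, and put
$$q=1-d/n,\qquad a=qd,\qquad\lambda=a^2/2.$$
Then $q\ge\beta/2$, so $a=\Theta(d)$ and $\lambda=\Theta(d^2)$.

**Step 2: the branch set.** We claim that there is a partition $V=T\cup U$ with $|T|=d$ such that:

- **(a)** the set $\mathcal D$ of non-adjacent pairs in $T$ has size at most $(1+o(1))\lambda$;
- **(b)** for each $x\in T$, the set $N_x=N(x)\cap U$ has size at least $(1-o(1))a$;
- **(c)** for each $S\subseteq U$,
$$e(S,U\setminus S)\ge\frac a2\min\{|S|,\ |U\setminus S|,\ a\}-o(d^2).$$

Apply Theorem A with $\xi\to0$ slowly enough that there are at most $\log n$ parts $V_i$. Choose $T$ uniformly among the $d$-subsets of $V$. By Hoeffding's inequality for sampling without replacement, some choice satisfies
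$$\big||X\cap U|-q|X|\big|\le n^{2/3}$$
whenever $X$ is a part $V_i$ or the neighbourhood of a vertex. This gives (b).

Theorem A now gives $e(T,T)=(d/n)^2e(V,V)+o(d^2)$. Hence
$$|\mathcal D|\le\frac{d^2}{n^2}\binom{n-d}2+o(d^2)\le\lambda+o(d^2),$$
which is (a).

Given $S\subseteq U$, choose $\widehat S\subseteq V$ with $|\widehat S\cap V_i|=|S\cap V_i|/q+O(n^{2/3})$ for every $i$. The same relation then holds between $V\setminus\widehat S$ and $U\setminus S$. By Theorem A,
$$e(S,U\setminus S)=q^2\,\partial(\widehat S)+o(d^2).$$
Applying (2) to $\widehat S$ proves (c).

**Step 3: spreading the demands.** For each demand $\{x,y\}\in\mathcal D$, consider $G[U\cup\{x,y\}]$ with the following capacities. Edges at $x$ have capacity $1/|N_x|$, edges at $y$ have capacity $1/|N_y|$, and edges inside $U$ have capacity $1/\lambda$.

Let $\mu_x$ be the uniform probability measure on $N_x$. For $S\subseteq U$, the cut with source side $\{x\}\cup S$ has capacity
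$$1-\mu_x(S)+\mu_y(S)+e(S,U\setminus S)/\lambda.$$
By (b),
$$\mu_x(S)-\mu_y(S)\le\min\{\mu_x(S),\ \mu_y(U\setminus S)\}\le\frac1a\min\{|S|,\ |U\setminus S|,\ a\}+o(1).$$
By (c), every cut therefore has capacity at least $1-o(1)$. The max-flow min-cut theorem gives an $x$–$y$ flow of value between $1-o(1)$ and $1$. We take it to be acyclic.

Now add the loads of all these flows. By (a), an edge inside $U$ has load at most $|\mathcal D|/\lambda\le1+o(1)$. A vertex $x\in T$ belongs to $d-1-|N(x)\cap T|$ demands. This number is at most $|N_x|$, because $\deg x>d$. So each edge from $x$ to $U$ has load at most $1$. After scaling all flows by $1-o(1)$, every edge has load at most $1$.

**Step 4: decomposing the flows.** Fix one flow $F$, from $x$ to $y$, and let $F(v)$ be the amount leaving $v$. Generate a random $x$–$y$ path by starting at $x$ and leaving each vertex $v\ne y$ along the arc $vv'$ with probability $F(vv')/F(v)$. Give each path a weight equal to its probability times the value of $F$.

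Induction along a topological order shows that the paths through an arc $e$ have total weight $F(e)$, and the paths through $v\in U$ have total weight $F(v)$. By the Markov property, the paths that use $e$ and later use $vv'$ have total weight at most
$$F(e)F(vv')/F(v).\tag{3}$$

Discard the paths that contain a vertex $v\in U$ with $F(v)<d^{-3/2}$. This loses weight at most $nd^{-3/2}=o(1)$.

The weighted sum of the path lengths is at most $2+n^2/\lambda$, which is bounded by a constant $K=K(\varepsilon,C)$. Discard also the paths longer than $K/\eta$. This loses weight at most $\eta$.

**Step 5: choosing the routes.** Form a hypergraph whose vertices are the demands and the edges of $G$. Each surviving path gives a hyperedge, of the same weight, consisting of its demand and its edges. Hyperedges have size at most $K/\eta+1$. Each vertex carries weight at most $1$, and the total weight is at least $(1-\eta-o(1))|\mathcal D|$.

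We bound the weight on each pair of distinct hypergraph vertices.

- Two demands carry weight $0$.
- A demand and an edge carry weight $O(1/d)$, by the capacities.
- Two edges incident with $T$ occur together for at most one demand, so they carry weight $O(1/d)$.
- An edge incident with $T$ and an edge inside $U$ occur together for at most $d$ demands, so they carry weight at most $d/\lambda=O(1/d)$.
- By (3), two edges inside $U$ carry weight at most $2|\mathcal D|\lambda^{-2}d^{3/2}=O(d^{-1/2})$.

For large $d$, Theorem B gives edge-disjoint paths for all but $3\eta|\mathcal D|\le\beta^2d^2/2$ demands. Their interiors lie in $U$, and they use no edge of $G[T]$. Thus $G$ strongly immerses a graph on $T$ with at most $\beta^2d^2/2$ non-adjacent pairs. Lemma 4 gives $\operatorname{si}(G)\ge\lfloor(1-4\beta)d\rfloor\ge(1-\varepsilon)d$. ∎

## 5. Large expanders

Define
$$\psi_k(x)=\min\{x,\ k^{1/4}x^{7/8}\}.$$
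This function is increasing and satisfies $\psi_k(x/8)\ge\psi_k(x)/8$.

**Proposition 6.** For all $0<\varepsilon,c<1$ there are $C$ and $k_0$ such that the following holds for every integer $k\ge k_0$. Let $H$ have $n\ge Ck$ vertices, minimum degree at least $k$, and at most $2kn$ edges. Suppose that
$$\partial(S)\ge c\,\psi_k(\operatorname{vol}S)\qquad\text{whenever }\operatorname{vol}S\le\tfrac12\operatorname{vol}V(H).\tag{4}$$
Then $\operatorname{si}(H)\ge(1-\varepsilon)k$.

Routing in expanders by random walks goes back to Broder, Frieze and Upfal [2]. Step 1 below is the standard spectral profile argument (see [13]). We include it because we need bounds that depend only on $n/k$.

*Proof.* Implicit constants depend only on $c$. Put $M=2e(H)$ and $\pi(v)=\deg(v)/M$. Then $kn\le M\le4kn$, so
$$1/n\le4\pi(v)\qquad\text{for every }v.\tag{5}$$

Let $Q$ be the transition matrix of simple random walk on $H$, and let $P=(I+Q)/2$ be that of the lazy walk. Both are self-adjoint for the inner product
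$$\langle f,g\rangle=\sum_v\deg(v)f(v)g(v),$$
and $P$ has spectrum in $[0,1]$. Write
$$\mathcal E(f)=\sum_{vw\in E(H)}(f(v)-f(w))^2=2\langle f,(I-P)f\rangle.$$

For a vertex $u$ and an integer $r\ge0$, let
$$f_r^u(v)=(QP^r)(u,v)/\deg v.$$
Then $f_{r+1}^u=Pf_r^u$ and $\langle f_r^u,1\rangle=1$. The minimum degree condition gives $\|f_0^u\|^2\le k^{-2}$.

**Step 1: decay of the walk.** We show that
$$\|f_r^u-1/M\|=O\big(k^{-1}(r+1)^{-2}\big).\tag{6}$$

Let $f\ge0$ satisfy $\langle f,1\rangle=1$. Put $\sigma=\|f-1/M\|^2=\|f\|^2-1/M$, and suppose $0<\sigma\le k^{-2}$. Let $b$ be a median of $f$ with respect to $\pi$. The mean minimises squared deviation and a median minimises absolute deviation, so
$$\|f-b\|^2\ge\sigma,\qquad\langle|f-b|,1\rangle\le1.$$
Hence one of $(f-b)_+$ and $(b-f)_+$, call it $g$, has $\|g\|^2\ge\sigma/2$ and $\langle g,1\rangle\le1$. Its support has volume at most $M/2$.

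Put $h=(g-\sigma/8)_+$. Since $h^2\ge g^2-\sigma g/4$, we have $\|h\|^2\ge\sigma/4$. The support of $h$ has volume at most $\min\{M/2,\,8/\sigma\}$. By (4), each subset $S$ of this support satisfies $\partial(S)\ge\theta\operatorname{vol}S$, where $\theta=c(k^2\sigma/8)^{1/8}$.

Integrating over the level sets of $h^2$ and applying Cauchy–Schwarz gives
$$\theta\|h\|^2\le\sum_{vw\in E(H)}|h(v)^2-h(w)^2|\le\sqrt{2\mathcal E(h)}\,\|h\|.$$
Thus $\mathcal E(f)\ge\mathcal E(h)\ge\theta^2\sigma/8$, and
$$\|f\|^2-\|Pf\|^2\ge\langle f,(I-P)f\rangle\ge\theta^2\sigma/16.$$

It follows that $z_r=k^2\|f_r^u-1/M\|^2$ satisfies $z_0\le1$ and
$$z_{r+1}\le z_r-(c^2/32)\,z_r^{5/4}.$$
By convexity, $z_{r+1}^{-1/4}\ge z_r^{-1/4}+c^2/128$ as long as $z_{r+1}>0$. This proves (6).

By (6), we can choose an integer $R=O((n/k)^{1/4})$ such that $\|f_R^u-1/M\|^2\le1/(2M)$ for all $u$. Put $L=2R+2$. Since $P\ge Q/2$ entrywise, all vertices $x,y$ satisfy
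$$P^L(x,y)\ge\tfrac14(QP^{2R}Q)(x,y)=\tfrac14\deg(y)\langle f_R^x,f_R^y\rangle\ge\pi(y)/8.\tag{7}$$
Also, by (6), the function $g^u=\sum_{r=0}^Lf_r^u$ satisfies
$$\|g^u\|\le(L+1)M^{-1/2}+O(1/k)=O(1/k).\tag{8}$$

**Step 2: random routes.** Choose vertices $u_1,\dots,u_k$ independently and uniformly. For each $i$, independently choose a uniformly random injection $j\mapsto a_{ij}$ from $[k]\setminus\{i\}$ to $N(u_i)$.

Given these choices, independently for each $i<j$, let $W_{ij}$ be an $L$-step lazy walk from $a_{ij}$ conditioned to end at $a_{ji}$. Let $W_{ji}$ be its reversal. By reversibility, $W_{ji}$ has the corresponding conditioned law from $a_{ji}$ to $a_{ij}$.

A *free walk from $u$* starts at a uniformly random neighbour of $u$ and makes $L$ lazy steps. It moves from $v$ to a given neighbour $w$ at some time with probability at most $g^u(v)$.

The vertex $a_{ji}$ is independent of $u_i$ and the injection at $i$. By (5) and the stationarity of $\pi$, its law is at most $4\pi$ pointwise. Together with (7), this gives the following comparisons, conditional on $u_i=u$.

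- The law of $W_{ij}$ is at most $32$ times the law of a free walk from $u$.
- For distinct $j,l\ne i$, the joint law of $(W_{ij},W_{il})$ is at most $2\cdot32^2$ times the law of two independent free walks from $u$.

For the second comparison, note that the two walks are independent given $u_i$ and the injection at $i$. Moreover, the law of $(a_{ij},a_{il})$ is at most twice that of two independent uniform neighbours.

Finally, (5) and stationarity show that the average of $g^u(v)$ over uniform $u$ is at most $4(L+1)/M$. So $W_{ij}$ uses any specified edge with probability $O(L/M)$.

**Step 3: few conflicts.** Call a pair $\{i,j\}$ *bad* if one of the following five events occurs.

1. *One of $u_i,u_j$ is chosen more than once.* This has probability at most $2k/n$.

2. *$W_{ij}$ visits $u_l$ for some $l\notin\{i,j\}$.* By independence, this has probability at most $k(L+1)/n$.

3. *$W_{ij}$ visits $u_i$ or $u_j$.* By (8), a free walk from $u$ visits $u$ with probability at most
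$$\sum_{v\in N(u)}g^u(v)=\deg(u)\langle g^u,f_0^u\rangle=O(\deg(u)/k^2).$$
The average degree is at most $4k$, so this event has probability $O(1/k)$.

4. *$W_{ij}$ shares an edge with the walk of a pair disjoint from $\{i,j\}$.* Each such walk is independent of $W_{ij}$, so the probability is $O(k^2L^2/M)=O(kL^2/n)$.

5. *$W_{ij}$ shares an edge with $W_{il}$ or $W_{jl}$ for some $l\notin\{i,j\}$.* Two independent free walks from $u$ share an edge with probability at most
$$\sum_{vw\in E(H)}(g^u(v)+g^u(w))^2\le2\|g^u\|^2=O(k^{-2}).$$
Summing over $l$, this event has probability $O(1/k)$.

A pair is therefore bad with probability $O(1/k+\sqrt{k/n})$. Put $\beta=\varepsilon/5$. If $C$ and $k_0$ are large enough, some outcome has at most $\beta^2k^2/2$ bad pairs. Fix such an outcome, and let $F$ be the graph of good pairs on $[k]$.

For each good pair $\{i,j\}$, take the edge $u_ia_{ij}$, then an $a_{ij}$–$a_{ji}$ path inside $W_{ij}$, then the edge $a_{ji}u_j$. The walks of good pairs are edge-disjoint and avoid all the vertices $u_l$. The end edges are distinct because the maps $j\mapsto a_{ij}$ are injective.

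Hence $F$, with its isolated vertices deleted, is strongly immersed in $H$. Isolated vertices play no part in a clique immersion of order at least two. So Lemma 4 gives $\operatorname{si}(H)\ge\lfloor(1-4\beta)k\rfloor\ge(1-\varepsilon)k$. ∎

## 6. Proof of Theorem 1

We pass to an expanding subgraph, in the spirit of Komlós and Szemerédi [15]. Such subgraphs were previously used for immersions in [18].

Assume $\varepsilon<1$, and put $\gamma=\varepsilon/5$ and $k=\lfloor(1-2\gamma)d\rfloor$. If $n\le d/\gamma$, apply Proposition 5. Otherwise
$$e(G)>dn-d^2\ge(1-\gamma)dn\ge(1+\gamma)kn.$$

For $s\ge1$ define
$$h(s)=(1+\gamma)k-\gamma k\min\{1,(k/s)^{1/8}\}.$$
This function is nondecreasing and takes values in $[k,(1+\gamma)k]$. Let $H$ be a minimal nonempty subgraph of $G$ with $e(H)\ge Nh(N)$, where $N=|V(H)|$. By minimality $e(H)=\lceil Nh(N)\rceil$, so $kN\le e(H)\le2kN$.

From now on we work in $H$. Every nonempty proper vertex subset $S$, of size $s$, has $e(S)<sh(s)$. Applying this to the complement of $S$ gives
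$$\partial(S)\ge Nh(N)-(N-s)h(N-s)-e(S)\ge sh(N)-e(S).\tag{9}$$
In particular, $H$ has minimum degree at least $k$.

Suppose $s\le N/2$. If $s\le k$, then (9) gives $\partial(S)\ge ks/2$. If $s>k$, it gives
$$\partial(S)\ge s\big(h(N)-h(s)\big)\ge\gamma(1-2^{-1/8})\,ks\,(k/s)^{1/8}.$$
In both cases $\partial(S)\ge(\gamma/13)\psi_k(ks)$.

Also $\operatorname{vol}S=2e(S)+\partial(S)\le4ks+\partial(S)$. So either $\partial(S)\ge\operatorname{vol}(S)/2$ or $ks\ge\operatorname{vol}(S)/8$. Either way,
$$\partial(S)\ge(\gamma/104)\,\psi_k(\operatorname{vol}S).$$
For an arbitrary cut, apply this to the side with fewer vertices. Since $\psi_k$ is increasing, (4) holds with $c=\gamma/104$.

Let $C$ be given by Proposition 6 for the parameters $\gamma$ and $c$. If $N\ge Ck$, that proposition gives $\operatorname{si}(H)\ge(1-\gamma)k$. If $N<Ck$, Proposition 5 gives the same conclusion, because $e(H)\ge kN>\phi_k(N)$. For large $d$ we conclude that
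$$\operatorname{si}(G)\ge(1-\gamma)k\ge(1-\varepsilon)d.\qquad∎$$

## 7. Proof of Theorem 3

We combine Theorem 1 with the Kempe chain argument of [1, 12]. Let $r=\chi(G)$. By passing to a subgraph, assume that deleting any vertex lowers the chromatic number.

Let $v$ have minimum degree, and properly colour $G-v$ with $r-1$ colours. Every colour appears on $N(v)$. Let $s$ be the number of colours that appear there exactly once. Then
$$\deg v\ge2(r-1)-s.$$
For each such colour $i$, let $x_i$ be the neighbour of $v$ with that colour.

Any two of these vertices, $x_i$ and $x_j$, are joined by a path in $G-v$ using only colours $i$ and $j$. Otherwise we could swap the two colours on the two-coloured component containing $x_i$, and then give $v$ colour $i$. Paths for different colour pairs are edge-disjoint, and none has a vertex $x_l$ in its interior. Thus $\operatorname{si}(G)\ge s$.

If $s\ge2r/3$, we are done. Otherwise the minimum degree exceeds $4r/3-2$, so $e(G)>(2r/3-1)|V(G)|$. Theorem 1 with $d=\lfloor2r/3\rfloor-1$ gives $\operatorname{si}(G)\ge(2/3-o(1))r$. ∎
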